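# Non-uniqueness for the homogeneous Boltzmann equation with very soft potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct uncountably many weak solutions of the three-dimensional homogeneous Boltzmann equation without cutoff that share one compactly supported initial datum of finite entropy. They conserve mass, momentum and energy and satisfy the entropy inequality, and there is no forcing. The result holds whenever $-2<\gamma<-2s$, for a kernel that is a smooth modification of the power law kernel and is comparable to it. If also $\gamma>\max(-3/2,-4s)$, the solutions are bounded for small positive times and can be placed in any prescribed supercritical Prodi–Serrin class.

## 1. Introduction

### 1.1. The spatially homogeneous Boltzmann equation

We study the Cauchy problem
$$\partial_tf=Q(f,f),\qquad f(0)=f_{\rm in},\qquad t\ge0,\ v\in\mathbb R^3,\tag{1.1}$$
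where
$$Q(f,f)(v)=\int_{\mathbb R^3}\int_{\mathbb S^2}B(u,\sigma)\big(f(v')f(v_*')-f(v)f(v_*)\big)\,d\sigma\,dv_*,$$
$u=v-v_*$, $v'=\frac12(v+v_*+|u|\sigma)$ and $v'_*=v+v_*-v'$. The kernel is a product
$$B(u,\sigma)=\Phi(|u|)\,b(\cos\theta),\qquad \cos\theta=\widehat u\cdot\sigma,\qquad \widehat u=u/|u|,$$
supported in $\theta\le\pi/2$. We put $\beta(\theta)=2\pi\sin\theta\,b(\cos\theta)$.

Throughout, $B_0$ is a given *power law kernel*:
$$\Phi_0(r)=r^\gamma,\qquad C_0^{-1}\theta^{-1-2s}\le\beta_0(\theta)\le C_0\,\theta^{-1-2s},\qquad 0<s<1.\tag{1.2}$$
The potential is very soft when $\gamma+2s<0$. An interaction potential $r^{1-\mathfrak p}$ gives $s=1/(\mathfrak p-1)$ and $\gamma=1-4s$, and is very soft for $2<\mathfrak p<3$.

In the very soft range, the known uniqueness theorems assume more than finite mass, energy and entropy. We show that some additional assumption is necessary for the following kernels. A *modulation* of $B_0$ is a product kernel with
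$$\Phi(r)=r^\gamma\omega(r),\qquad \beta=\beta_0+\beta_1,\tag{1.3}$$
where $\omega\ge1$ is smooth, $\omega(Kr)=\omega(r)$ for some $K>1$, and $0\le\beta_1\in C_c^\infty(0,\pi/2)$. Thus $B_0\le B\le CB_0$, the angular singularity is unchanged, and $|\Phi^{(k)}(r)|\le C_kr^{\gamma-k}$ for all $k$. The modulation is *$\delta$-thin* if $\beta_1$ is supported in $(0,\delta)$ and $\omega=1$ outside $\bigcup_{j\in\mathbb Z}\{|K^jr-1|\le\delta\}$.

### 1.2. Notations

We write $f_*=f(v_*)$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The ball with center $x$ and radius $\rho$ is $\mathsf B_\rho(x)$, and $\mathsf B_\rho=\mathsf B_\rho(0)$. We fix a smooth radial function $\varphi$ with $\mathbf 1_{\mathsf B_1}\le\varphi\le\mathbf 1_{\mathsf B_2}$.

For given $\theta$, collisions are parametrized by a unit vector $\mathbf n\perp u$:
$$v'-v=v_*-v_*'=-\sin^2(\theta/2)\,u+\tfrac12|u|\sin\theta\;\mathbf n,\qquad |v'-v|\le\tfrac12\theta|u|.\tag{1.4}$$
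Let $\operatorname{Av}$ denote the average over the circle of such $\mathbf n$, and set
$$\Delta_\theta\phi=\operatorname{Av}\big[\phi(v')+\phi(v'_*)-\phi(v)-\phi(v_*)\big].$$
Since $\operatorname{Av}\mathbf n=0$, Taylor's formula gives
$$|\Delta_\theta\phi|\le\min\big(4\|\phi\|_\infty,\ \theta^2|u|^2\|\nabla^2\phi\|_\infty\big).\tag{1.5}$$

For $\gamma>-2$, a *weak solution* is a nonnegative function $f$, weakly continuous from $[0,\infty)$ to $L^1$, with the following properties:

- it conserves mass, momentum and energy;
- it satisfies $H(f(t))+\int_0^t\mathscr D(f)\le H(f_{\rm in})$, where $H(f)=\int f\log f$ and $\mathscr D$ is the entropy dissipation;
- for all $\phi\in C^2_c(\mathbb R^3)$,
$$\frac d{dt}\int f\phi\,dv=\frac12\iint ff_*\,\Phi(|u|)\int_0^{\pi/2}\beta(\theta)\,\Delta_\theta\phi\,d\theta\,dv\,dv_*.\tag{1.6}$$

### 1.3. Main results and related literature

Weak solutions exist for data of finite mass, energy and entropy [13]. Fournier and Guérin [5] proved a stability estimate for product kernels with a general kinetic factor $\Phi$. It gives uniqueness among solutions for which
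$$J_\gamma(f(t)):=\sup_v\int|v-v_*|^\gamma f(t,v_*)\,dv_*$$
is integrable in time. For $\gamma+2s>0$ they deduced uniqueness for all finite entropy data with enough moments.

For very soft power law kernels, Alonso, Gervais and Lods [2] obtained $L^p$ estimates and, for suitable $L^2$ data, stability under the Prodi–Serrin condition
$$\langle\cdot\rangle^{|\gamma|}f\in L^{\mathsf r}(0,T;L^q),\qquad \frac{2s}{\mathsf r}+\frac3q=3+\gamma+2s.\tag{1.7}$$
The corresponding critical exponent for the data is $p_c=3/(3+\gamma+2s)$. Imbert, Silvestre and Villani [7] excluded blow-up for the physical kernels by proving that the Fisher information decreases. Dong, Guo and Ji [4] proved well-posedness in critical Sobolev spaces with a logarithmic correction. None of these results decides uniqueness for supercritical data.

**Theorem 1.1.** *Let $B_0$ satisfy (1.2) with $-2<\gamma<-2s$. Let $\delta>0$ and*
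$$1<p<\min\Big(\frac3{3+\gamma+2s},\ \frac6{6+\gamma}\Big).$$
*There exist a $\delta$-thin modulation of $B_0$ and a compactly supported nonnegative $f_{\rm in}\in L^p(\mathbb R^3)$ with the following property. For every $T>0$, problem (1.1) has uncountably many weak solutions whose restrictions to $[0,T]$ are distinct. All their polynomial moments are locally bounded in time.*

If $\gamma+4s\ge0$, as for inverse power potentials, every $p\in(1,p_c)$ is allowed. In a smaller range of parameters we also control the solutions pointwise.

**Theorem 1.2.** *Let $\max(-3/2,-4s)<\gamma<-2s$ and $\delta>0$. There exist $\varepsilon\in(0,\delta)$, a $\delta$-thin modulation of $B_0$, a compactly supported $f_{\rm in}$ and constants $C,T_0>0$ such that the conclusion of Theorem 1.1 holds with solutions satisfying*
$$f(t,v)\le C\big(|v|+t^{1/(2s+\varepsilon)}\big)^{-(3+\gamma+2s+\varepsilon)},\qquad 0\le t\le T_0.\tag{1.8}$$

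**Corollary 1.3.** *Let $\gamma,s$ be as in Theorem 1.2, and let $\mathsf r,q\in[1,\infty]$ satisfy*
$$\frac{2s}{\mathsf r}+\frac3q>3+\gamma+2s .$$
*For some modulation of $B_0$, uniqueness fails among weak solutions satisfying both*
$$\langle\cdot\rangle^{|\gamma|}f\in L^{\mathsf r}(0,T_0;L^q)\qquad\text{and}\qquad J_\gamma(f(t))\le C/t\quad(0<t\le T_0).$$

So, for the kernels (1.3), no Prodi–Serrin uniqueness criterion holds beyond the line (1.7). Likewise, time integrability of $J_\gamma$ cannot be weakened to $J_\gamma=O(1/t)$. In terms of inverse power potentials, Theorem 1.1 applies for $7/3<\mathfrak p<3$ and Theorem 1.2 for $13/5<\mathfrak p<3$.

To our knowledge, these are the first examples of non-uniqueness among energy-conserving solutions of a homogeneous elastic Boltzmann equation. In Wennberg's example for hard potentials [14], the energy increases. The recent examples for hard spheres [10] are spatially inhomogeneous. Gismondi, Golding and Novack [6] construct anomalous steady states of an isotropic model of the Landau equation, in a generalized sense of solution.

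**Remark 1.4 (Scope).** The modulation is essential to the proof. It depends on $p$ or $\varepsilon$, and the constant in $B\le CB_0$ is large. We do not settle uniqueness for the unmodified kernel $B_0$, and we do not treat $\gamma\le-2$. Our results show that a proof of uniqueness for $B_0$ must use more than the size of the kernel and of its derivatives.

**Remark 1.5 (Cutoff kernels).** The proof of Theorem 1.1 uses only the upper bound on $\beta_0$. Taking $s$ small, it also gives non-uniqueness for modulations of bounded angular kernels, for all $-2<\gamma<0$ and $1<p<6/(6+\gamma)$.

### 1.4. Link with the coagulation equation and strategy of proof

Norris [9] proved non-uniqueness for Smoluchowski's equation using an infinite chain of species in which each depletes its neighbor. Truncations at even and at odd levels have different limits. We borrow this idea; a related alternation between scales appears in [3] for the Navier–Stokes equations. Elastic collisions neither create nor destroy particles, so depletion has to be replaced by another mechanism.

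Our datum contains very concentrated clusters at points $x_n\to0$, and consecutive segments $[x_n,x_{n-1}]$ are orthogonal. The distance between consecutive clusters lies in a narrow window where $\omega$ is large. Grazing collisions move particles almost orthogonally to the relative velocity. So collisions between clusters $n+1$ and $n$ barely change the distance between these two, but they move cluster $n$ out of its window with cluster $n-1$. A light cluster can thus prevent a heavier one from acting on the next. Smaller scales act first, and the clusters alternate between being active and being inhibited.

For Theorem 1.2 we add a power law background. The diffusion it generates is too slow to disturb the chain, but fast enough to prevent concentration. We prove this by a barrier argument in the spirit of Silvestre [11].

### 1.5. Organization of the paper

Section 2 defines the kernel and the datum and proves local mass estimates. Section 3 proves Theorem 1.1. Section 4 proves Theorem 1.2 and Corollary 1.3. Standard technical facts are gathered in Appendix A.

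## 2. The construction and local mass estimates

### 2.1. The kernel and the initial datum

Fix an interval $[D_0,D_1]\subset(0,|\gamma|/2)$ and take $D\in[D_0,D_1]$ such that
$$\varepsilon:=|\gamma|-2s-D>0 .$$
Put $\nu=|\gamma|-D=2s+\varepsilon$ and $\alpha=3-D$. Then $D<\nu<2$.

Choose $L\ge e^5$ with $L\exp(-e^{-4}L)\le1/8$. Then choose $K\ge100$ so that, for all $D\in[D_0,D_1]$,
$$K^{-D}\le\tfrac14,\qquad \mu:=K^{D-\nu}\le\frac1{100L^2}.$$
Set $\Theta=K^\nu\ge1/\mu$ and $\chi_0=1/(L\Theta)\le\mu$.

The remaining parameters are a large number $M$, small numbers $a,\eta\in(0,1)$, and $\kappa>0$. We put $\theta_0=M\eta$ and assume, for a fixed exponent $\delta_1>0$, that
$$\varepsilon\kappa\le\eta^3,\qquad \kappa\le\eta^{2s+\delta_1}.\tag{2.1}$$
Constants $C,c$ may depend on $B_0,D_0,D_1,L,K$. Unless stated otherwise, they do not depend on $D,\varepsilon,M,a,\eta,\kappa$ or on the indices introduced below.

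Let $r_n=K^{-n}$, and let $\chi$ be smooth with $\mathbf 1_{[-3,3]}\le\chi\le\mathbf 1_{[-4,4]}$. Let $\beta_*\le C/\theta_0$ be a smooth probability density supported in $[\theta_0,2\theta_0]$. Our kernel is
$$\Phi(r)=r^\gamma\Big[\chi_0+\sum_{j\in\mathbb Z}\chi\Big(\frac{r/r_j-1}\eta\Big)\Big],\qquad \beta=\beta_*+\varepsilon\kappa\,\beta_0 .\tag{2.2}$$
For small $\eta$ we have $\Phi(r)\le2r^\gamma$. Division by $\chi_0\varepsilon\kappa$, which only rescales time, turns (2.2) into a modulation of $B_0$. It is $\delta$-thin when $\eta$ is small.

Let $e_n=(1,0,0)$ for odd $n$ and $e_n=(0,1,0)$ for even $n$. Define
$$x_n=\sum_{j>n}r_je_j,\qquad m_n=r_n^D,\qquad \lambda_n=m_{n+1}r_{n+1}^\gamma=r_{n+1}^{-\nu}.$$
Then $x_{n-1}-x_n=r_ne_n$, $r_{n+1}\le|x_n|\le1.01\,r_{n+1}$ and $\lambda_n=\Theta\lambda_{n-1}$. If $n\ge j+2$, then
$$1+\tfrac13K^{-2}\le\frac{|x_j-x_n|}{r_{j+1}}\le1.01,\qquad \sin\angle(x_j-x_n,e_i)\ge c\quad(i=1,2).\tag{2.3}$$
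Summing geometric series, we find
$$m_{n-1}r_n^\gamma=\mu\lambda_n,\qquad \sum_{|j-n|\ge2}m_j|x_j-x_n|^\gamma\le\tfrac12\lambda_n.\tag{2.4}$$

*Cluster* $n$ is the uniform density $F_n$ of mass $m_n$ on $\mathsf B_{\eta r_{n+1}/2}(x_n)$. The initial datum is
$$f_{\rm in}=a|v|^{-\alpha}\mathbf 1_{\mathsf B_1}+\sum_{n\ge1}F_n .$$
It satisfies
$$f_{\rm in}\le C\eta^{-3}|v|^{-\alpha}\mathbf 1_{\mathsf B_1},\qquad \int_{\mathsf B_\rho}f_{\rm in}\le C\rho^D\quad(\rho>0).\tag{2.5}$$
In particular, $f_{\rm in}\in L^p$ for $p<3/\alpha$.

For $N\ge1$ and $\tau\in[0,1]$, let $f^{N,\tau}$ solve the Boltzmann equation with datum
$$a\max(|v|,r_{N+2})^{-\alpha}\mathbf 1_{\mathsf B_1}+\sum_{n=1}^NF_n+\tau F_{N+1}\ \le\ f_{\rm in}$$
and with the bounded kernel
$$\Phi_N(|u|)=\Phi(|u|)\big(1-\varphi(u/r_{N+4})\big),\qquad \beta_N=\beta\,\mathbf 1_{\theta\ge\eta r_{N+4}} .$$
By the classical theory for bounded kernels [12], this solution is global and belongs to $C^1([0,\infty);L^1)$. It is conservative, satisfies the entropy inequality, and depends continuously on $\tau$ in $L^1$.

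### 2.2. Estimates for the collision operator

We index the part $\beta_*$ of the angular kernel by $i=1$ and the part $\varepsilon\kappa\beta_0$ by $i=0$. Let $\mathcal N_i(\lambda)$ be the integral of $\min(1,\theta^2\lambda^2)$ against part $i$. Then
$$\mathcal N_1(\lambda)\le\min(1,4\theta_0^2\lambda^2),\qquad \mathcal N_0(\lambda)\le C\varepsilon\kappa\min(\lambda^2,\lambda^{2s}).$$
Define
$$E_1(h)=(\theta_0/h)^\nu,\qquad E_0(h)=\varepsilon\kappa h^{-2}+\kappa h^{-2s},\qquad E=E_0+E_1,\qquad \varpi=\theta_0^\nu+\kappa .$$
Note that $E(1)\le3\varpi$.

**Lemma 2.1.** *Let $f\ge0$ satisfy $\int_{\mathsf B_\rho}f\le\mathcal M\rho^D$ for all $\rho\ge r$. Let $0<h\le1$, with $h\ge\theta_0$ if $i=1$.*

*(a) For $|v|\le4r$,*
$$\int f_*|u|^\gamma\,\mathcal N_i\Big(\frac{|u|}{hr}\Big)dv_*\le C\mathcal M\,r^{-\nu}E_i(h).$$

*(b) Let $\phi$ be supported in $\mathsf B_{2r}$, with $|\phi|\le1$ and $|\nabla^2\phi|\le(hr)^{-2}$. The contribution of part $i$ to the right side of (1.6), with $|\Delta_\theta\phi|$ in place of $\Delta_\theta\phi$, is at most $C\mathcal M^2r^{D-\nu}E_i(h)$. The pairs with $v,v_*\notin\mathsf B_{4r}$ contribute at most $C\mathcal M^2r^{D-\nu}E_i(1)$.*

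*Proof.* (a) Since $\gamma>-2$, the region $|u|\le r$ contributes at most $C\mathcal Mr^{-\nu}h^{-2}$ times $\theta_0^2$ for $i=1$, or times $\varepsilon\kappa$ for $i=0$. The dyadic shells $|u|\sim2^kr$ contribute $C\mathcal Mr^{-\nu}$ times
$$\sum_{k\ge0}2^{-k\nu}\min\big(1,4^k\theta_0^2h^{-2}\big)\le C(\theta_0/h)^\nu\qquad\text{or}\qquad \varepsilon\kappa h^{-2s}\sum_{k\ge0}2^{-k\varepsilon}\le C\kappa h^{-2s}.$$

(b) For pairs with one velocity in $\mathsf B_{4r}$, use (1.5) and (a). If both velocities lie outside this ball, only $\phi(v')$ and $\phi(v_*')$ can be nonzero, and they play symmetric roles. By (1.4), $\phi(v')\neq0$ forces $\theta|u|\ge|v|$. Applying (a) at radius $|v|$ with $h=1$, these pairs contribute at most
$$C\mathcal ME_i(1)\int_{|v|>4r}f\,|v|^{-\nu}dv\le C\mathcal M^2r^{D-\nu}E_i(1),$$
because $D<\nu$. ∎

**Proposition 2.2.** *There is a constant $C_1$ such that, with $\ell(t)=(C_1\varpi t)^{1/\nu}$, every $f=f^{N,\tau}$ satisfies*
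$$\int_{\mathsf B_\rho}f(t)\le C\rho^D\qquad\text{for }\rho\ge\ell(t).\tag{2.6}$$
*If $\rho\ge\ell(t)$, $\theta_0\le h\le1$, and $\phi$ is supported in $\mathsf B_{2\rho}$ with $|\phi|\le1$ and $|\nabla^2\phi|\le(h\rho)^{-2}$, then*
$$\Big|\int\big(f(t)-f(0)\big)\phi\Big|\le C\rho^{D-\nu}\,t\,E(h).\tag{2.7}$$

*Proof.* Fix $r>0$ and let $\mathcal M(t)=\sup_{\rho\ge r}\rho^{-D}\int f(t)\varphi(v/\rho)\,dv$. By (2.5) and Lemma 2.1,
$$\mathcal M(t)\le C+C\varpi r^{-\nu}\int_0^t\mathcal M^2 .$$
Hence $\mathcal M(t)\le2C$ as long as $\varpi t\le c\,r^\nu$. This proves (2.6). A second application of Lemma 2.1(b) gives (2.7). ∎

## 3. The chain of clusters and non-uniqueness

In Sections 3.1 and 3.2, $f=f^{N,\tau}$ with $\tau\in\{0,1\}$. The clusters *present* in its datum are $1,\dots,N'$, where $N'=N+\tau$.

Let $h_0=\eta^{3/4}$ and define
$$\psi_n(v)=\varphi\Big(\frac{v-x_n}{h_0r_{n+1}}\Big),\qquad [\![\phi]\!]_n=\frac1{m_n}\int f\,\phi\,\psi_n\,dv,\qquad T_n=\frac L{\lambda_{n-1}} .$$
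The coordinates
$$\xi_n(v)=\frac{e_n\cdot(v-x_n)}{\eta r_n},\qquad \zeta_n(v)=\frac{e_{n+1}\cdot(v-x_n)}{\eta r_{n+1}}$$
measure the displacement from $x_n$ along the segments to $x_{n-1}$ and $x_{n+1}$. Fix smooth functions $g_\pm$ with
$$\mathbf 1_{[-1/2,1/2]}\le g_-\le\mathbf 1_{[-1,1]},\qquad \mathbf 1_{[-5,5]}\le g_+\le\mathbf 1_{[-6,6]} .$$
We follow the quantities
$$P_n^-=[\![g_-(\xi_n)]\!]_n,\qquad P_n^+=\sup_{y\in\mathbb R}[\![g_+(\xi_n-y)]\!]_n,\qquad Z_n=[\![g_-(\zeta_n)]\!]_n .$$
The frequency of collisions with particles near cluster $j$ is
$$\mathsf k_j(t,v)=\int f_*\,\psi_j(v_*)\,\Phi(|v-v_*|)\,dv_*$$
if $j$ is present. We set $\mathsf k_j=0$ otherwise.

When we study cluster $n$, we restrict to $0\le t\le T_{n-1}$. The symbol $o(1)$ denotes a quantity that becomes arbitrarily small on choosing **first $M$ large, then $a$ small, then $\eta$ small**. This is uniform in $n,N,t,v,y,D$, and in $\kappa$ subject to (2.1).

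### 3.1. Evolution of a single cluster

Fix a present cluster $n$ and put $r=r_{n+1}$. Then $T_{n-1}=L\Theta^2r^\nu$ and $r^{D-\nu}\le m_n\lambda_n$.

For fixed $M$, the quantities $\ell(T_{n-1})/r$, $E(h_0)$ and $E_0(\eta)$ tend to zero with $\eta$. Proposition 2.2 therefore shows, for each fixed $J$, that
$$\frac1{m_j}\int f(t)\psi_j\to1\quad\text{as }\eta\to0,\qquad\text{for present }j\text{ with }|j-n|\le J.\tag{3.1}$$
In the same way, $\int_{\mathsf B_{3h_0r}(x_n)}f(t)\le2m_n$ for small $\eta$. At time zero, $P_n^\pm$ and $Z_n$ equal $1+o(1)$.

**Lemma 3.1.** *On the support of $\psi_n$ we have $\mathsf k_{n-1}\le(2\mu+o(1))\lambda_n$. If cluster $n+1$ is present, then on the same set*
$$\chi_0+g_-(\zeta_n)P^-_{n+1}-o(1)\ \le\ \frac{\mathsf k_{n+1}}{\lambda_n}\ \le\ \chi_0+P^+_{n+1}+o(1).\tag{3.2}$$

*Proof.* The first bound follows from $\Phi(|u|)\le2|u|^\gamma$, (2.4) and (3.1). For $v\in\operatorname{supp}\psi_n$ and $v_*\in\operatorname{supp}\psi_{n+1}$, we have $u=re_{n+1}+(v-x_n)-(v_*-x_{n+1})$. Hence
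$$\frac{|u|/r-1}\eta=\zeta_n(v)-\xi_{n+1}(v_*)+O(h_0^2/\eta),\qquad h_0^2/\eta=\eta^{1/2}.$$
For small $\eta$, the value of $\chi$ at this point lies between $g_-(\zeta_n(v))\,g_-(\xi_{n+1}(v_*))$ and $g_+(\xi_{n+1}(v_*)-\zeta_n(v))$. Integration in $v_*$ gives (3.2). ∎

The next lemma is the main step. It says that a slab of cluster $n$ is unaffected by the neighbor on its axis, and is only emptied by the other clusters.

**Lemma 3.2.** *For $g\in\{g_-,g_+\}$ and $y\in\mathbb R$,*
$$\frac d{dt}[\![g(\xi_n-y)]\!]_n=-[\![g(\xi_n-y)(\mathsf k_{n+1}+\mathsf k')]\!]_n+o(1)\lambda_n,\tag{3.3}$$
$$\frac d{dt}[\![g(\zeta_n)]\!]_n=-[\![g(\zeta_n)(\mathsf k_{n-1}+\mathsf k')]\!]_n+o(1)\lambda_n,\tag{3.4}$$
*where $\mathsf k'$ is a function satisfying $0\le\mathsf k'\le\chi_0\lambda_n$ on the support of $\psi_n$.*

*Proof.* For (3.3), take $\phi=g(\xi_n-y)\psi_n$, $e=e_n$ and $j_0=n-1$. For (3.4), take $\phi=g(\zeta_n)\psi_n$, $e=e_{n+1}$ and $j_0=n+1$. In both cases $x_{j_0}-x_n$ is parallel to $e$, the support of $\phi$ lies in $\mathsf B_{2r}$, and $|\nabla^2\phi|\le C(\eta r)^{-2}$.

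We decompose (1.6) using auxiliary parameters $\rho_0\in(0,1/2)$, $J\ge2$ and $R=K^{J+1/2}$. All errors below are expressed in units of $m_n\lambda_n$.

*Step 1: the singular part.* By Lemma 2.1(b), the part $\varepsilon\kappa\beta_0$ contributes at most $CE_0(\eta)\le C(\eta+\eta^{\delta_1})$. From now on we consider only $\beta_*$.

*Step 2: small and large relative velocities.* If $|u|\le\rho_0r$ and $\Delta_\theta\phi\ne0$, both velocities lie in $\mathsf B_{4r}$. By (1.5),
$$\Phi(|u|)\,|\Delta_\theta\phi|\le CM^2r^{-2}|u|^{2+\gamma}.$$
By (2.6), these pairs contribute at most $CM^2\rho_0^{2+\gamma}$.

Among the pairs with $|u|>Rr$, those with one velocity in $\mathsf B_{4r}$ contribute at most $CR^{-\nu}$, by (2.6). The others contribute at most $C\theta_0^\nu$, by Lemma 2.1(b).

By symmetry, the remaining term is
$$\iint_{\rho_0r<|u|\le Rr}ff_*\,\Phi_N(|u|)\int\beta_*(\theta)\operatorname{Av}\big[\phi(v')-\phi(v)\big]\,d\theta\,dv\,dv_* .\tag{3.5}$$
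Here $|v'-v|\le\theta_0Rr\le h_0r$ for small $\eta$. So only $v\in\mathsf B_{3h_0r}(x_n)$ and $v_*\in\mathsf B_{2Rr}$ contribute.

*Step 3: partners outside the clusters.* Let $\mathcal J$ be the set of present $j$ with $|j-n|\le J$. Apply (2.7) to
$$\psi_{\rm rem}=\varphi\Big(\frac{\cdot}{2Rr}\Big)\Big(1-\sum_{j\in\mathcal J}\psi_j\Big).$$
At time zero, its support contains only background mass and clusters with $j>n+J$. Hence
$$r^{-D}\int f(t)\psi_{\rm rem}\le C(aR^D+K^{-DJ})+o_\eta(1),$$
where $o_\eta(1)\to0$ as $\eta\to0$ with the other parameters fixed. Inserting $\psi_{\rm rem}(v_*)$ in (3.5) therefore gives at most $C\rho_0^\gamma(aR^D+K^{-DJ})+o_\eta(1)$.

*Step 4: partners in the clusters.* Now insert $\psi_j(v_*)$ in (3.5), with $j\in\mathcal J$. For $j=n$ the result is zero, since $|u|\le5h_0r<\rho_0r$. For $j\ne n$, the restrictions on $|u|$ hold automatically and $\Phi_N(|u|)=\Phi(|u|)$.

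If $|j-n|\ge2$, then (2.3) gives $\Phi(|u|)=\chi_0|u|^\gamma$ for small $\eta$. By (2.4) and (3.1), on $\mathsf B_{3h_0r}(x_n)$ we have
$$\mathsf k':=\sum_{j\in\mathcal J,\ |j-n|\ge2}\mathsf k_j\le\chi_0\lambda_n,\qquad \sum_{j\in\mathcal J\setminus\{n\}}\mathsf k_j\le4\lambda_n .$$

If $j=j_0$, then $\widehat u=\pm e+O(h_0)$. Formula (1.4) gives $|e\cdot(v'-v)|\le C(\theta_0h_0+\theta_0^2)r$ and $|v'-v|\le C\theta_0r$. Thus
$$|\phi(v')-\phi(v)|\le C\big(Mh_0+M^2\eta+M\eta/h_0\big)=o_\eta(1).$$

If $j\neq j_0$, then $\sin\angle(u,e)\ge c$. This follows from (2.3), or from orthogonality when $j$ is the other neighbor. As $\mathbf n$ runs over its circle with angular coordinate $\mathsf t$, the argument of $g$ at $v'$ has the form $y'+\mathsf A\cos\mathsf t$, with $\mathsf A\ge cM$. The proportion of $\mathsf t$ for which it lies in $[-6,6]$ is at most $C\mathsf A^{-1/2}$. Therefore $\operatorname{Av}\phi(v')\le CM^{-1/2}$.

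The terms $-\phi(v)$ for $j\neq n,j_0$ give the main terms of (3.3) and (3.4). The total error is at most
$$C\big(M^{-1/2}+M^2\rho_0^{2+\gamma}+R^{-\nu}+\rho_0^\gamma K^{-DJ}+\rho_0^\gamma aR^D\big)+o_\eta(1).$$
It becomes arbitrarily small on choosing $M$, $\rho_0$, $J$, $a$ and $\eta$ in this order. ∎

### 3.2. Active and inhibited clusters

Call cluster $n$

- *active* if $P_n^-(t)\ge e^{-4}$ for $0\le t\le T_n$;
- *inhibited* if $P_n^+(T_{n+1})\le\dfrac1{4L}$ and $\displaystyle\lambda_{n-1}\int_0^{T_{n-1}}P_n^+\,dt\le1$.

**Proposition 3.3.** *Choose $M$ large, then $a$ small, then $\eta$ small, independently of $N$ and $D$, and assume (2.1). Cluster $n\le N'$ is active if $N'-n$ is even, and inhibited if $N'-n$ is odd.*

*Proof.* We use downward induction on $n$. Every interval of integration below has length at most $L\Theta^2/\lambda_n$. So an error $o(1)\lambda_n$ integrates to $o(1)$, uniformly in $n$.

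*Suppose that cluster $n+1$ is absent or inhibited.* In the first case, read $P^+_{n+1}$ as zero. By (3.2) and (3.3),
$$\frac d{dt}P_n^-\ge-\lambda_n\big(P_{n+1}^++2\chi_0\big)P_n^--o(1)\lambda_n .$$
We have $\lambda_n\int_0^{T_n}P^+_{n+1}\le1$ and $\chi_0\lambda_nT_n=1$. Thus $P_n^-\ge e^{-3}-o(1)$ on $[0,T_n]$, and cluster $n$ is active.

*Suppose that cluster $n+1$ is active.* By (3.4) and Lemma 3.1,
$$\frac d{dt}Z_n\ge-3\mu\lambda_nZ_n-o(1)\lambda_n .$$
Since $\lambda_nT_{n+1}=L$, we get $Z_n\ge1-3\mu L-o(1)$ on $[0,T_{n+1}]$.

Fix $y$, and write $P=[\![g_+(\xi_n-y)]\!]_n$ and $U=[\![g_+(\xi_n-y)\,g_-(\zeta_n)]\!]_n\ge0$. By (3.2) and (3.3),
$$\frac{dP}{dt}\le-\chi_0\lambda_nP-\lambda_nP^-_{n+1}U+o(1)\lambda_n .\tag{3.6}$$
The inequality $g_+g_-\ge g_++g_--1$ and (3.1) give $U\ge P-3\mu L-o(1)$ on $[0,T_{n+1}]$. On this interval $P^-_{n+1}\ge e^{-4}$. Integrating (3.6), we obtain
$$P(T_{n+1})\le\exp(-e^{-4}L)+3\mu L+o(1)\le\frac1{4L}.$$
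For later times we keep only the first term of (3.6):
$$P(t)\le\frac1{4L}\,e^{-\chi_0\lambda_n(t-T_{n+1})}+o(1),\qquad T_{n+1}\le t\le T_{n-1}.$$
These bounds are uniform in $y$. Since $P_n^+\le2$ and $\lambda_{n-1}/(\chi_0\lambda_n)=L$,
$$\lambda_{n-1}\int_0^{T_{n-1}}P_n^+\,dt\le\frac{2L}\Theta+\frac14+o(1)\le1 .$$
So cluster $n$ is inhibited. ∎

### 3.3. Proof of Theorem 1.1

Choose $0<D<\min(|\gamma|-2s,|\gamma|/2)$ with $p<3/(3-D)$, and take $D_0=D_1=D$ and $\delta_1=1$. Fix $M,a,\eta$ as in Proposition 3.3, with $\eta$ small enough for $\delta$-thinness. Fix $\kappa$ satisfying (2.1).

Given $T>0$, choose $n\ge1$ with $T_{n+1}<T$. For $N\ge n$, consider the continuous function
$$\tau\longmapsto\frac1{m_n}\int f^{N,\tau}(T_{n+1},v)\,g_-(\xi_n(v))\,\psi_n(v)\,dv,\qquad 0\le\tau\le1.$$
By Proposition 3.3 and $P_n^-\le P_n^+$, it is at least $e^{-4}$ at one endpoint and at most $1/(4L)<e^{-4}$ at the other. Hence, for any $z\in[1/(4L),e^{-4}]$, it takes the value $z$ at some $\tau_N$.

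By Lemma A.1, a subsequence of $f^{N,\tau_N}$ converges to a weak solution $f_z$ of (1.1) with datum $f_{\rm in}$. It satisfies
$$\frac1{m_n}\int f_z(T_{n+1})\,g_-(\xi_n)\,\psi_n\,dv=z .$$
Different values of $z$ give solutions that differ at time $T_{n+1}<T$. Rescaling time as explained after (2.2) completes the proof. ∎

## 4. Pointwise bounds and the Prodi–Serrin scale

Assume now that $\max(-3/2,-4s)<\gamma<-2s$. Set
$$D_1=|\gamma|-2s<\frac{|\gamma|}2,\qquad D_0=\frac{D_1}2,\qquad \delta_0=1-\frac{2|\gamma|}3>0,\qquad \delta_1=\frac12\min(\delta_0,2s).$$
Fix $M$ and $a$ as in Proposition 3.3; constants may now depend on them. Take $\kappa=\eta^{2s+\delta_1}$, so that $\varpi\le C\eta^{2s}$.

We will choose $\eta$ small, and then $\varepsilon$ small, with $D=D_1-\varepsilon$. This is legitimate because the constants of Sections 2 and 3 do not depend on $D$. We always require $\varepsilon\kappa\le\eta^3$.

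### 4.1. The barrier

For $f=f^{N,\tau}$ and $0\le t\le T_0$, define
$$\rho(t,v)=\Big(|v|^2+\big(r_{N+2}^\nu+\ell(t)^\nu\big)^{2/\nu}\Big)^{1/2},\qquad G(t,v)=A\,e^{t/T_0}\rho(t,v)^{-\alpha}.$$
Here $A=C_2\eta^{-3}$, with $C_2\ge1$ chosen so that $f(0)\le G(0)/2$. Since $\nu<2$, differentiation gives
$$\partial_tG\ge\big(T_0^{-1}-C\varpi\rho^{-\nu}\big)G.\tag{4.1}$$

Fix $(t,v)$ and write $\rho=\rho(t,v)$. As $\rho\ge\ell(t)$, the mass bound (2.6) holds at all radii at least $\rho$. For a function $F$, put
$$\mathcal K[F]=\int f(v+z)\int\beta_N(\theta)\,\widetilde\Phi_N(|z|,\theta)\operatorname{Av}_{\mathbf n\perp z}F(v+y)\,d\theta\,dz,\tag{4.2}$$
where
$$y=|z|\tan(\theta/2)\,\mathbf n,\qquad \widetilde\Phi_N(r,\theta)=\frac{\Phi_N\big(r/\cos(\theta/2)\big)}{\cos^3(\theta/2)}\le Cr^\gamma .$$
By Lemma A.2, $\partial_tf(v)=\mathcal K[f]-\mathsf k f(v)$, where $\mathsf k=\int f(v+z)\Phi_N(|z|)\,dz\int\beta_N\,d\theta$.

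Let $\widetilde G=G\,\varphi(4(\cdot-v)/\rho)$. It agrees with $G$ on $\mathsf B_{\rho/4}(v)$, and satisfies $\widetilde G+\rho^2|\nabla^2\widetilde G|\le CG(v)$. We have
$$\mathcal K[f]-\mathsf kG(v)\le I_1+I_2+I_3-I_4,\tag{4.3}$$
where
$$I_1=(\mathcal K[1]-\mathsf k)\,G(v),\qquad I_2=\mathcal K[\widetilde G-G(v)],$$
$$I_3=\mathcal K[f\mathbf 1_{|y|>\rho/4}],\qquad I_4=\mathcal K[(G-f)\mathbf 1_{|y|\le\rho/4}].$$
In the next two lemmas we assume $f(t)\le G(t)$, so that $I_4\ge0$.

**Lemma 4.1.** *We have $I_1+I_2+I_3\le C(\eta^{\delta_0}+\varpi)\,\rho^{-\nu}G(v)$.*

*Proof.* *The term $I_1$.* Let $\Sigma=\bigcup_j\{z:\,||z|/r_j-1|\le6\eta\}$. By the mean value theorem,
$$|\widetilde\Phi_N-\Phi_N|\le C\theta^2\eta^{-1}|z|^\gamma .$$
For $\theta\le2\theta_0$ and small $\eta$, we have $1/\cos(\theta/2)\le1+\eta$. In that case the factor $\eta^{-1}$ can be replaced by $1+\eta^{-1}\mathbf 1_\Sigma(z)$.

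The region $|z|\ge\rho/10$ contributes at most $C\rho^{-\nu}$ to $\int f(v+z)|z|^\gamma dz$. On $\mathsf B_{\rho/4}(v)$, we have $f\le CA\rho^{-\alpha}$, and the mass of $f$ is at most $C\rho^D$. Summing over shells gives
$$\int f(v+z)|z|^\gamma dz\le CA^{|\gamma|/3}\rho^{-\nu},$$
$$\int_\Sigma f(v+z)|z|^\gamma dz\le C\rho^{-\nu}+C\sum_{r_j\le\rho/8}r_j^\gamma\min\big(\eta r_j^3A\rho^{-\alpha},\rho^D\big)\le C(\eta A)^{|\gamma|/3}\rho^{-\nu}.$$
Consequently,
$$|\mathcal K[1]-\mathsf k|\le C\Big[\theta_0^2\big(\eta^{-|\gamma|}+\eta^{-1-2|\gamma|/3}\big)+\varepsilon\kappa\,\eta^{-1-|\gamma|}\Big]\rho^{-\nu}\le C\eta^{\delta_0}\rho^{-\nu}.$$

*The term $I_2$.* Since $\operatorname{Av}y=0$,
$$|\operatorname{Av}\widetilde G(v+y)-G(v)|\le CG(v)\min\big(1,\theta^2|z|^2/\rho^2\big).$$
Lemma 2.1(a) gives $|I_2|\le C\varpi\rho^{-\nu}G(v)$.

*The term $I_3$.* Where $|v+y|\ge|v|/2$, we have $f(v+y)\le8G(v)$. The condition $|y|>\rho/4$ implies $\theta|z|\ge\rho/4$. By Lemma 2.1(a), this region contributes at most $C\varpi\rho^{-\nu}G(v)$.

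Suppose that $|v+y|<|v|/2$. Then the angle between $y$ and $-v$ is at most $\pi/6$, so $|v+z|\ge|z|/3$ for all $z\perp y$. On this plane, $f(v+z)\le CA|z|^{-\alpha}$. In (A.1), the part $\beta_*$ requires $|z|\sim|y|/\theta_0$. Hence the density of the measure $\mathcal K$ at $y$ is at most
$$\frac{CA}{|y|^2\theta_0}\Big(\frac{|y|}{\theta_0}\Big)^{-1-\nu}+\frac{CA\,\varepsilon\kappa}{|y|^{3+2s}}\int_{|y|}^\infty\frac{dr}{r^{1+\varepsilon}}\le CA\varpi|y|^{-3-\nu}.$$
Since $|y|>\rho/4$ and $\int_{\mathsf B_\rho}f\le C\rho^D$, this region contributes at most $CA\varpi\rho^{-\alpha-\nu}\le C\varpi\rho^{-\nu}G(v)$. ∎

**Lemma 4.2.** *There is $c>0$ with the following property. For each small $\eta$ and all sufficiently small $\varepsilon$, there is $\rho_*>0$, independent of $N,\tau,T_0$, such that*
$$I_4\ge c\,\eta^{\delta_1}\rho^{-\nu}G(v)\qquad\text{whenever }\rho\le\rho_* .$$

*Proof.* Let $w=C_3\eta\rho$, with $C_3\ge1$ fixed below. For small $\eta$ we have $2w\le\rho/4$, and $G(v)/2\le G\le3G(v)$ on $\mathsf B_{2w}(v)$. Define
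$$W(\mathbf n)=\frac1{wG(v)}\int_w^{2w}(G-f)(v+\varrho\mathbf n)\,d\varrho,\qquad \mathbf n\in\mathbb S^2 .$$
Then $0\le W\le3$. By (2.6), the mean of $W$ is at least
$$\frac12-\frac{C\rho^D}{w^3G(v)}\ge\frac12-\frac C{C_3^3}\ge\frac14$$
for large $C_3$.

Let $\mathcal RW(\widehat z)$ be the average of $W$ over the great circle orthogonal to $z$. In $I_4$, keep only the part $\varepsilon\kappa\beta_0$, the region $\rho\le|z|\le1$, and the angles for which $w\le|y|\le2w$. The truncations defining $\Phi_N$ and $\beta_N$ are inactive there, since $\rho\ge r_{N+2}$. Changing variables from $\theta$ to $|y|$, we obtain
$$I_4\ge c\,\varepsilon\kappa\,w^{-2s}G(v)\int_{\rho\le|z|\le1}f(v+z)\,|z|^{\gamma+2s}\,\mathcal RW(\widehat z)\,dz.\tag{4.4}$$

We claim that there is $\Lambda\ge2$, depending on $\eta$ but not on $\varepsilon$, such that
$$\int_{r\le|z|\le2r}f(v+z)\,\mathcal RW(\widehat z)\,dz\ge c\,r^D\qquad\text{for }\Lambda\rho\le r\le\tfrac14.\tag{4.5}$$
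Fix a nonzero $\vartheta\in C_c^\infty(1,2)$ with $0\le\vartheta\le1$. Let $W_\iota$ be the smooth approximation of $\mathcal RW$ given by Lemma A.3, and put $\phi(v+z)=\vartheta(|z|/r)\,W_\iota(\widehat z)$.

On the annulus, $f(t,v+z)\le CAr^{-\alpha}$. So the left side of (4.5) is at least $\int f(t)\phi-CA\iota^{1/4}r^D$. By (2.7) and $\ell(t)\le r/\Lambda$,
$$\int f(t)\phi\ge\int f(0)\phi-C_\iota\Lambda^{-2s}r^D .$$
The background in the datum gives $f(0)\ge a(3r)^{-\alpha}$ on the support of $\phi$. Hence $\int f(0)\phi\ge c\,r^D$. Choosing $\iota$ small and then $\Lambda$ large proves (4.5).

Now take $\varepsilon$ so small that $\Lambda^\varepsilon\le2$, and sum (4.5) over $r=2^k\Lambda\rho\le1/4$. Note that $\gamma+2s+D=-\varepsilon$ and $\sum_{k\ge0}2^{-k\varepsilon}\ge1/\varepsilon$. For $\rho$ below some $\rho_*>0$, the integral in (4.4) is therefore at least $c\,\varepsilon^{-1}\rho^{-\varepsilon}$. Thus $I_4\ge c\,\kappa\eta^{-2s}\rho^{-\nu}G(v)$, and $\kappa\eta^{-2s}=\eta^{\delta_1}$. ∎

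### 4.2. Proof of Theorem 1.2

We have $\eta^{\delta_0}+\varpi\le C\eta^{2\delta_1}$. Choose $\eta$ small enough for Proposition 3.3, for $\delta$-thinness, and for the lower bound in Lemma 4.2 to exceed the sum of the errors in Lemma 4.1 and (4.1).

Next choose $\varepsilon<\min(\delta,D_0)$ small enough for (2.1) and Lemma 4.2. Finally take $T_0^{-1}=C\rho_*^{-\nu}$ with $C$ large, which absorbs the errors in the region $\rho>\rho_*$. By (4.3), whenever $t\le T_0$ and $f(t)\le G(t)$,
$$\mathcal K[f]-\mathsf kG\le\partial_tG,\qquad\text{that is,}\qquad \partial_t(G-f)\ge-\mathsf k\,(G-f)\quad\text{a.e.}$$

The function $t\mapsto\|f(t)/G(t)\|_\infty$ is continuous by Lemma A.2, and is at most $1/2$ at $t=0$. Suppose it first reaches $1$ at a time $t_1\le T_0$. Since $\mathsf k$ is bounded for fixed $N$, and $G(t_1)\le eG(0)$,
$$G(t_1)-f(t_1)\ge\tfrac12e^{-\|\mathsf k\|_\infty t_1}G(0)\ge c_NG(t_1)$$
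with $c_N>0$. This is a contradiction. Hence
$$f^{N,\tau}(t,v)\le eA\big(|v|^2+\ell(t)^2\big)^{-\alpha/2}\qquad\text{for }0\le t\le T_0,$$
uniformly in $N$ and $\tau$. The bound passes to the solutions $f_z$ constructed as in Section 3.3. Since $\nu=2s+\varepsilon$ and $\alpha=3+\gamma+2s+\varepsilon$, it is (1.8). ∎

### 4.3. Proof of Corollary 1.3

Apply Theorem 1.2 with $\delta$ so small that $\nu/\mathsf r+3/q>\alpha$. By (1.8), $\|f(t)\|_{L^q(\mathsf B_1)}$ is bounded if $q\alpha<3$. It grows at most logarithmically as $t\to0$ if $q\alpha=3$, and is $O(t^{-(\alpha-3/q)/\nu})$ if $q\alpha>3$. In each case it belongs to $L^{\mathsf r}(0,T_0)$.

Outside $\mathsf B_1$, the solution is bounded and has bounded moments of all orders, which accounts for the weight $\langle v\rangle^{|\gamma|}$. Finally, by rearrangement and $3+\gamma-\alpha=-\nu$,
$$J_\gamma(f(t))\le C\int|v|^\gamma\big(|v|+t^{1/\nu}\big)^{-\alpha}dv=\frac{C'}t .\qquad∎$$

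## Appendix A. Technical results

**Lemma A.1.** *For any $\tau_N\in[0,1]$, a subsequence of $f^{N,\tau_N}$ converges weakly in $L^1$, at every time, to a weak solution with kernel (2.2) and datum $f_{\rm in}$. All moments of the limit are locally bounded in time.*

*Proof.* We follow the usual argument; see [13]. Constants here may depend on all the parameters except $N$. The data increase nowhere above $f_{\rm in}$ and converge to it pointwise. By (2.5) and dominated convergence, their moments and entropies converge.

For $k\ge2$, Taylor's formula and $-2<\gamma<0$ give
$$\Phi(|u|)\,|\Delta_\theta\langle\cdot\rangle^k|\le C_k\theta^2\big(\langle v\rangle+\langle v_*\rangle\big)^k .$$
Gronwall's lemma then bounds all moments uniformly in $N$ on bounded time intervals. The entropy bound gives weak compactness in $L^1$, and (1.5) gives weak equicontinuity in time. So a subsequence converges weakly at every time, and the products $ff_*$ converge weakly as well.

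For $\phi\in C_c^2$, the functions $\Phi_N\int\beta_N\Delta_\theta\phi\,d\theta$ are bounded by $C|u|^{2+\gamma}$ and converge locally uniformly. Thus (1.6) passes to the limit. The moment bounds preserve the conservation laws.

The entropy is weakly lower semicontinuous. So is the dissipation for any fixed truncated kernel, being a convex functional of $ff_*$. The truncated kernels increase to (2.2), so Fatou's lemma and monotone convergence give the entropy inequality. ∎

The next lemma is a form of Carleman's representation; see [1, 11].

**Lemma A.2.** *The gain term for the truncated kernel equals $\mathcal K[f]$, as defined in (4.2). The measure $\mathcal K$ has the following density in $y$:*
$$\frac1{\pi|y|^2}\int_{z\perp y,\ |z|\ge|y|}f(v+z)\,\widetilde\Phi_N(|z|,\theta)\,\beta_N(\theta)\cos^2(\theta/2)\,d^2z,\qquad \tan(\theta/2)=\frac{|y|}{|z|}.\tag{A.1}$$
*Moreover, $t\mapsto\langle\cdot\rangle^\alpha f^{N,\tau}(t)$ is continuous with values in $L^\infty$.*

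*Proof.* In a collision, $v'-v\perp v'-v_*$ and $|v'-v_*|=|u|\cos(\theta/2)$. Fix $v_*$ and $\theta$, and change variables from $v$ to $v'$ in the weak form of the gain term. By rotation invariance, the pair of directions is exchanged without changing its measure. The radial variable contributes $\cos^{-3}(\theta/2)$. This gives (4.2).

For fixed $z$, pass from $(\theta,\mathbf n)$ to $y\in z^\perp$. The identity $|z|^{-1}dz\,d^2y=|y|^{-1}dy\,d^2z$ on $\{z\cdot y=0\}$ then gives (A.1).

Finally, $z\perp y$ implies $\langle v\rangle\le\langle v+z\rangle\langle v+y\rangle$. Hence
$$\langle v\rangle^\alpha\mathcal K[f]\le C_N\|\langle\cdot\rangle^\alpha f\|_{L^1}\|\langle\cdot\rangle^\alpha f\|_{L^\infty}.$$
The equation can therefore be solved by iteration in the intersection of these two weighted spaces. The moment bounds and Gronwall's lemma show that this solution is global. ∎

**Lemma A.3.** *Let $0\le W\le3$ on $\mathbb S^2$, and let $W_\iota=e^{\iota\Delta_{\mathbb S^2}}\mathcal RW$ for $0<\iota\le1$. Then $W_\iota\ge0$ has the same mean as $W$, and*
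$$\|W_\iota\|_{C^2}\le C_\iota,\qquad \|W_\iota-\mathcal RW\|_{L^2}\le C\iota^{1/4}.$$

*Proof.* Both operators preserve positivity and means, and the heat kernel is smooth. On spherical harmonics of degree $l$, the Funk transform $\mathcal R$ acts as multiplication by the Legendre value $\mathrm P_l(0)=O((1+l)^{-1/2})$. The last bound follows from
$$\sup_{l\ge0}\,(1+l)^{-1/2}\big(1-e^{-\iota l(l+1)}\big)\le C\iota^{1/4}.\qquad∎$$

## References

[1] R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, *Entropy dissipation and long-range interactions*, Arch. Ration. Mech. Anal. 152 (2000).

[2] R. Alonso, P. Gervais, B. Lods, *Conditional integrability and stability for the homogeneous Boltzmann equation with very soft potentials*, arXiv:2403.15613.

[3] M. P. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, 2025.

[4] T. Dong, S. Guo, J. Ji, *Uniqueness for the spatially homogeneous Boltzmann equation in critical Sobolev spaces*, arXiv:2608.22579.

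[5] N. Fournier, H. Guérin, *On the uniqueness for the spatially homogeneous Boltzmann equation with a strong angular singularity*, J. Stat. Phys. 131 (2008), 749–781.

[6] N. Gismondi, W. Golding, M. Novack, *A sharp rigidity/flexibility threshold for the isotropic Landau equation*, arXiv:2608.13758.

[7] C. Imbert, L. Silvestre, C. Villani, *On the monotonicity of the Fisher information for the Boltzmann equation*, arXiv:2409.01183.

[9] J. R. Norris, *Smoluchowski's coagulation equation: uniqueness, non-uniqueness and a hydrodynamic limit for the stochastic coalescent*, Ann. Appl. Probab. 9 (1999), Section 3.

[10] OpenAI, *Nonuniqueness for the periodic hard-sphere Boltzmann equation* and *Nonuniqueness with local conservation for the hard-sphere Boltzmann equation*, preprints, 2026.

[11] L. Silvestre, *A new regularization mechanism for the Boltzmann equation without cut-off*, Comm. Math. Phys. 348 (2016).

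[12] L. Arkeryd, *On the Boltzmann equation, I and II*, Arch. Ration. Mech. Anal. 45 (1972).

[13] C. Villani, *On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations*, Arch. Ration. Mech. Anal. 143 (1998).

[14] B. Wennberg, *An example of nonuniqueness for solutions to the homogeneous Boltzmann equation*, J. Stat. Phys. 95 (1999).
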